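\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Res}{\operatorname{Res}}

\title[Besse metrics on weighted projective spaces]{On metrics on weighted projective spaces\\ all of whose geodesics are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Riemannian metric with only closed geodesics on a weighted complex projective space has, up to scaling, the geodesic periods of the standard metric. There is no restriction on the dimension or the weights. We also determine the strata of the orbifold of geodesics and their rational cohomology rings. This extends Lange's rigidity theorem for simply connected $2$-orbifolds to all even dimensions.
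\end{abstract}
\maketitle

\section{Introduction}

A Riemannian manifold or orbifold is called \emph{Besse} if all its geodesics are closed. Berger conjectured that the prime geodesics of a simply connected Besse manifold have equal lengths. For spheres this was confirmed by Gromoll and Grove in dimension two \cite{GG}, by Radeschi and Wilking in dimensions at least four \cite{RW}, and by Dittmer in dimension three \cite{Di}. For orbifolds the statement fails, but Lange found a substitute in dimension two: the geodesic periods of a Besse $2$-orbifold depend, up to scaling, only on its diffeomorphism type \cite{La}. The central case of his theorem is that of the spindles $S^2(p,q)$.

Odd-dimensional Besse orbifolds are covered by manifolds, by a theorem of Amann, Lange and Radeschi \cite{ALR}. In even dimensions the spindles generalize as follows. For $m\geq1$ and positive integers $a_0,\dots,a_m$ without common divisor, let $S^1=\R/\Z$ act on $\Sigma=S^{2m+1}$ by $\theta\cdot(z_j)=(e^{2\pi ia_j\theta}z_j)$. The quotient is the \emph{weighted projective space} $\CP^m_a$. The round metric induces the \emph{standard} Besse metric on it, whose geodesics were studied by Guillemin, Uribe and Wang \cite{GUW}. To our knowledge, the periods of general Besse metrics have not been determined on any bad orbifold of dimension greater than two. Our main result is the following.

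\begin{thmA}
Up to scaling, every Besse metric on $\CP^m_a$ has the same geodesic periods, with multiplicities, as the standard metric. These periods are the numbers
\[
\frac{\gcd\{a_l\mid l\in I\cup J\}}{\gcd\{a_i+a_j\mid i\in I,\ j\in J\}},
\]
where $I,J\subset\{0,\dots,m\}$ are non-empty and $|I\cap J|\neq1$.
\end{thmA}

As in \cite{La}, the \emph{period} of a prime geodesic is its length as a parametrized curve. The multiplicity of a period is the number, possibly infinite, of trajectories with that period. For example, a normalized Besse metric on $\CP^2_{(2,3,5)}$ has the periods $1,\frac12,\frac15,\frac17,\frac18$, and each of the last three belongs to exactly one trajectory. For $m=1$ we recover the periods of simply connected spindles, and for trivial weights the theorem is Berger's assertion for $\CP^m$. We do not settle whether the periods are determined by the topology on every Besse orbifold. In particular, finite quotients of $\CP^m_a$ and weighted quaternionic projective spaces are not treated here.

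Theorem A follows from a description of the \emph{orbifold of oriented geodesics} $\Orb_g$ of $\Orb=\CP^m_a$. Let $Y\subset T^*\Sigma$ be the manifold of unit covectors that annihilate the $S^1$-orbits, so that $Y/S^1=T^1\Orb$. We will lift the geodesic flow to a periodic $S^1$-equivariant flow $\varphi_t$ on $Y$. If $\varphi_1=\mathrm{id}$, then $(\theta,t)\in T^2=\R^2/\Z^2$ acts on $Y$ by $(-\theta)\cdot\varphi_t$, and $\Orb_g=Y/T^2$. Let $z,w\in H^2(\Orb_g;\Q)$ be the Euler classes of the characters $\theta$ and $t$.

\begin{thmB}
After scaling the metric we have $\varphi_1=\mathrm{id}$, and the following holds for every finite subgroup $K<T^2$. Set
\begin{gather*}
I=\{i\mid t=a_i\theta\text{ on }K\},\qquad J=\{j\mid t=-a_j\theta\text{ on }K\},\\
g^+=\prod_{i\in I}(a_iz-w),\qquad g^-=\prod_{j\in J}(a_jz+w).
\end{gather*}
\begin{enumerate}
\item If $I$ and $J$ are non-empty and disjoint, then $Y^K$ is connected and $H^*(Y^K/T^2;\Q)=\Q[z,w]/(g^+,g^-)$.
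\item If $I=J$ and $|I|\geq2$, then $Y^K$ is connected and $H^*(Y^K/T^2;\Q)=\Q[z,w]/(g^+,(g^+-g^-)/w)$.
\item In all other cases $Y^K$ is empty.
\end{enumerate}
\end{thmB}

The proof in \cite{La} rests on the classification of Seifert fiberings of lens spaces. We use Morse theory instead. In Section \ref{sec:pre} we introduce a loop space whose equivariant homology classes are rational functions of one variable, and we show that its energy is perfect. In Section \ref{sec:proof} we first study very long geodesics. We show that the associated rational functions have few zeros and that their poles fill long arithmetic progressions. Reduction modulo large primes transports this structure to geodesics of every length. As a result the fixed point sets in $Y$ are encoded by the crossings of an arrangement of lines in the $(\theta,t)$-plane. Time reversal then determines the slopes of the lines.

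Several ideas are borrowed. Perfectness is proved with an index gap and large primes, as in \cite{RW}. The duality in step b) is an equivariant variant of constructions of Goresky--Hingston \cite{GH} and Cieliebak--Hingston--Oancea \cite{CHO}. Treating the deck transformation of a loop space as a difference operator on equivariant cohomology goes back to Givental \cite{Gi}.

\section{Preliminaries}\label{sec:pre}

\subsection{Lifts of the geodesic flow}
Let $\Orb=\Sigma/S^1$ be Besse. For the sake of an induction we allow the weights to have a common divisor. We write $A=\sum a_j$. Let $\xi$ generate the $S^1$-action, let $\mu(p)=p(\xi)$ be its moment map on $T^*\Sigma$, and let $r(p)=-p$. A \emph{lift} is a periodic flow $\varphi$ on $Y$ that covers the geodesic flow, commutes with $S^1$ and satisfies $r\varphi_t=\varphi_{-t}r$.

Lifts exist. To see this we may assume that the action is effective. Choose an invariant metric on $\Sigma$ for which $\Sigma\to\Orb$ is a Riemannian submersion, and let $\psi$ be its geodesic flow on $Y$. The geodesics of a Besse orbifold have a common period \cite[Appendix]{ALR}, say $1$. Thus $\psi_1(y)=f(y)\cdot y$ for a smooth map $f:Y\to S^1$ that is invariant under $S^1$ and $\psi$. Since $H^1(Y/S^1;\Q)=0$, we can take $f$ to be real valued. Then $f+f\circ r$ is an integer $k$, and $(t(k/2-f))\cdot\psi_t$ is a lift of period $2$.

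We fix a lift and scale so that $\varphi_1=\mathrm{id}$. This period need not be minimal. For $\tau=(\theta,t)\in\R^2$ let $Y^\tau$ be the fixed point set and $X^\tau=Y^\tau/T^2$. The action of $T^2$ is almost free and the components of $X^\tau$ are closed symplectic orbifolds. We fix a common multiple $\nu$ of the weights and of the orders of the isotropy groups. We call $t>0$ a \emph{length} if some $Y^{(\theta,t)}$ is non-empty. All lengths lie in $\frac1\nu\Z$.

\begin{lem}\label{lem:H}
The norm on $\mu^{-1}(0)$ extends to a smooth, positive, $1$-homogeneous function $H$ on $T^*\Sigma\setminus0$, invariant under $S^1$ and $r$, with the following properties. Its Hamiltonian flow extends $\varphi$ and is $1$-periodic on a conic neighborhood of $Y$. For large $c$ the function $H^2+c\mu^2$ has positive definite fiberwise Hessian.
\end{lem}
\begin{proof}
Let $\zeta$ generate $\varphi$ and let $\lambda$ be the Liouville form. Choose a $1$-form $\beta$ on $Y$, invariant under $T^2$ and $r$, with $\beta(\xi)=1$ and $\beta(\zeta)=0$. Moser's argument, with invariant homogeneous primitives, identifies a conic neighborhood of $Y$ with
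\begin{equation}\label{eq:model}
\bigl(Y\times\{(H_0,\mu)\mid|\mu|<\varepsilon H_0\},\ H_0\lambda+\mu\beta\bigr),
\end{equation}
equivariantly for $S^1$ and $r$. Here the flow of $H_0$ is $\varphi\times\mathrm{id}$. Put $H^2=|p|^2+\chi(\mu/\delta|p|)(H_0^2-|p|^2)$, where $\chi$ is an even cutoff function equal to $1$ near $0$. As $H_0^2-|p|^2$ is divisible by $\mu$, the Hessian of the second summand along the hyperplanes $\mu=\mathrm{const}$ is $O(\delta)$. For small $\delta$ the Hessian of $H^2$ is thus positive along these hyperplanes. The last claim follows by compactness.
\end{proof}

\subsection{The loop space}\label{sub:loop}
Let $F$ be the reversible Finsler metric on $\Sigma$ dual to $(H^2+c\mu^2)^{1/2}$. On $\cL=H^1(S^1,\Sigma)\times\R$ we consider
\[
E(\gamma,\theta)=\int_0^1F(\dot\gamma+\theta\xi)^2,\qquad\cL^y=\{\sqrt E<y\},\qquad\cL^0=\{E=0\}.
\]
This is the energy of the path $s\mapsto(\theta s)\cdot\gamma(s)$, which closes up with \emph{twist} $\theta$. It is invariant under three symmetries: the torus $\T=S^1\times S^1$, whose first factor acts on $\Sigma$ and whose second factor rotates loops; the \emph{shift} $q(\gamma,\theta)=((-s)\cdot\gamma(s),\theta+1)$; and the \emph{reversal} $(\gamma,\theta)\mapsto(\gamma(-s),-\theta)$.

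We use the standard Morse theory of Finsler energies \cite{Ra,Lu}. The Palais--Smale condition holds modulo $q$, and passing a nondegenerate critical manifold amounts to attaching its negative disk bundle equivariantly.

Let $m_s=\#\{j\mid a_js\in\Z\}$. If $m_s>0$, then $\cL^0$ has one component with $\theta=s$, namely the fixed sphere $\Sigma^s\cong S^{2m_s-1}$. We call it the \emph{sector} $s$.

The critical points of $E(\cdot,\theta')$ are the $F$-geodesics with twist $\theta'$, and $\partial_\theta E=2\mu$ at such a point. In the model \eqref{eq:model} the time one map of the geodesic flow is $(c\mu)\cdot\varphi_H$. Hence there is $\varepsilon>0$ such that the critical points with $E>0$ and $|\mu|\leq\varepsilon\sqrt E$ lie on \emph{arcs}: for each $\tau=(\theta,t)$ with $t>0$ there is a family of critical manifolds $Y^\tau$ of $E(\cdot,\theta')$, where $\theta'=\theta+c\mu$, on which
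\[
E=t^2+(\theta'-\theta)^2/c.
\]
They are nondegenerate, because $d\tau$ has finite order and fixes the independent vectors $\xi$ and $\zeta$. In particular, the critical manifolds of $E$ outside $\cL^0$ are the $Y^\tau$, with twist $\theta$ and energy $t^2$. We denote the index of a component by $\iota$ or $\iota(\tau)$.

More generally, let $f$ be a function of $E$ and $\theta$, increasing in $E$. Its critical manifolds with $E>0$ and $|\mu|\leq\varepsilon\sqrt E$ correspond to its critical points along the arcs. A nondegenerate minimum has index $\iota$ and the same negative bundle as $Y^\tau$. A nondegenerate maximum has index $\iota+1$.

\begin{lem}\label{lem:index}
All indices are odd and all negative bundles are orientable. There is an integer $N\geq m$ such that, componentwise,
\[
2Nt-2m+1\leq\iota(\tau)\leq\iota(\tau)+\dim X^\tau\leq2Nt+2m-1.
\]
For an integer $k>t$ and $\tau'=(\theta,k-t)$ we have $Y^{\tau'}=rY^\tau$ and $\iota(\tau)+\iota(\tau')+\dim X^\tau=2Nk$.
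\end{lem}
\begin{proof}
Along $Y$ the linearized flow splits into two parts. On the span of $\xi,\zeta,\partial_\mu,\partial_H$ it is the flow of a free particle in the plane, which has index $0$. On $\ker\lambda\cap\ker\beta$ it is unitary for an invariant complex structure. The identification of the Morse index with the lower Conley--Zehnder index \cite{Du} gives
\[
\iota=\sum_{l=1}^{2m-1}(2\lceil\rho_l\rceil-1),\qquad\dim X^\tau=2\#\{l\mid\rho_l\in\Z\}.
\]
Here $e^{2\pi i\rho_l}$ are the eigenvalues of $d\tau$ on the second part, and $\sum\rho_l$ is the winding number of the determinant relative to the oriented vertical distribution. The winding speed is an $S^1$-invariant function on $Y$. Its mean along an orbit of $\varphi$ is an integer, hence a constant $N$. So $\sum\rho_l=Nt$. Passing to $(-\theta,k-t)$ conjugates the eigenvalues, and the reversal preserves indices. This proves the numerical claims; $N\geq m$ follows from $\iota(0,1)\geq0$.

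For $m\geq2$ we argue as in \cite{BT}. Choose $k$ with $k\tau\in\Z^2$ and let $\mathcal N$ be the negative bundle over $Y^{k\tau}=Y$. The negative bundle over $Y^\tau$ is the part of $\mathcal N$ fixed by the rotation through $1/k$. Since $Y$ is $2$-connected, $\mathcal N$ is spin, and this rotation lifts to the spin structure. Over $Y^\tau$ the lift is a section of the Clifford bundle whose term of lowest degree orients the $(-1)$-eigenbundle. The non-real eigenvalues give complex bundles, so the fixed part is orientable.

For $m=1$ the negative space is spanned by the lowest $\iota$ eigenfunctions of a scalar periodic Hill operator. As $\iota$ is odd, these spans form a vector bundle over the contractible space of all potentials, by Sturm theory. So the negative bundle is trivial.
\end{proof}

Throughout, a \emph{large} prime is one above a bound that depends only on the data fixed so far. If $Y^\tau\subset\cL$ has an isotropy group in $\T$ of order divisible by a large prime $p$, then $t/p$ is a length. Otherwise we say that it has \emph{no $p$-isotropy}. In that case its local $\T$-equivariant homology over $\Zp$ or $\F_p$ is $H_{*-\iota}(X^\tau)$. Over $\Q$ this always holds.

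\subsection{Homology classes as rational functions}
Homology has rational coefficients unless stated otherwise. Let $R=H^*(B\T)=\Q[x,u]$, where $x$ and $u$ belong to the two factors. The sector $s$ has equivariant cohomology $R/(x-su)^{m_s}$. Let $\cP$ be the space of $\phi\in\Q(x)$ that vanish at infinity and have a pole of order at most $m_s$ at each $s$. It is a free $\Q[q^{\pm1}]$-module of rank $A$, with $(q\phi)(x)=\phi(x-1)$. The variable $x$ acts by multiplication modulo polynomials.

Writing $\Res$ for the sum of all residues, we define $[\phi]_j\in H^\T_{2j}(\cL^0)$ by
\[
\langle[\phi]_j,P\rangle=\Res\bigl(P(x,1)\phi\bigr),
\]
where the form $P$ of degree $j$ may depend on the sector. Then $u\cap[\phi]_j=[\phi]_{j-1}$ and $x\cap[\phi]_j=[x\phi]_{j-1}$. The map $\cP\to H^\T_{2j}(\cL^0)$ is onto, and bijective for $j\geq m$. Integral classes correspond to integral partial fraction coefficients.

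We say that $\phi$ \emph{dies in $U\supset\cL^0$ in degree $j$} if $[\phi]_j=0$ in $H^\T_{2j}(U)$. Let $K^j_y\subset\cP$ consist of the functions that die in $\cL^y$ in degree $j$. In particular $K^j_y=\cP$ for $j<0$.

\begin{lem}\label{lem:total}
For large $p$ the homology $H^\T_*(\cL;\Zp)$ is free and even. There is a class $\varpi\in H^{2m}_\T(\cL)$ with $u\varpi=x^{m+1}$ that is non-zero on $\Omega\Sigma$. For $j\geq0$,
\[
K^j_\infty=\{\phi\in\cP\mid\phi=O(x^{-j-\lfloor j/m\rfloor-2})\text{ at infinity}\}.
\]
\end{lem}
\begin{proof}
The spectral sequences of the fibrations $\Omega\Sigma\to\cL_{S^1}\to\Sigma_{S^1}$ and $\cL_{S^1}\to\cL_\T\to\CP^\infty$ of Borel constructions collapse for parity reasons. This gives the first claim and $\dim H^{2j}_\T(\cL)=j+\lfloor j/m\rfloor+1$. Since $x^{m+1}=0$ on $\Sigma_{S^1}$, it is divisible by $u$ on $\cL_\T$. On $\cL^0$, with $u=1$, the monomials of degree $2j$ in $\varpi,x,u$ yield all $x^i$ with $i\leq j+\lfloor j/m\rfloor$. These are linearly independent, so the monomials span $H^{2j}_\T(\cL)$. The remaining claims follow.
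\end{proof}

The proof also shows that $q$ acts unipotently on $H^\T_{2j}(\cL)$.

\subsection{Iteration and perfectness}
A \emph{region} is a set $U=\{\sqrt E<\rho(\theta)\}$, where $\rho>0$ is smooth, constant near infinity and $|\rho'|\leq\varepsilon$. Its \emph{height} is $\max\rho$. A \emph{tent at $(\sigma,y)$} is a region of height $y$ such that $\rho=y$ near $\sigma$ and $\rho$ is so small near infinity that $\theta$ is bounded on each component. For a tent we also take $\rho$ generic, so that each component is built from finitely many handles.

For a large prime $p$ let $U^{\mathrm{sing}}$ be the set of points of $U$ fixed by a subgroup of $\T$ of order $p$. The set $\cL^{\mathrm{sing}}$ is the disjoint union of the image of the iteration map $(\gamma,\theta)\mapsto(\gamma(p\,\cdot),p\theta)$ and its translates under $q,\dots,q^{p-1}$. It contains all sectors, and the image itself contains those in $p\Zp$. For $\phi\in\cP$ let $\phi_0$ be the sum of its principal parts at points of $p\Zp$, and set
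\[
\hat\phi(x)=p\,\phi_0(px).
\]

\begin{lem}\label{lem:iterate}
Let $U$ be a region of height $y$.
\begin{enumerate}
\item The groups $H^\T_i(U,\cL^0)$ and $H^\T_i(U,U^{\mathrm{sing}};\Zp)$ vanish for $i>2Ny+2m$.
\item Let $U_p=\{\sqrt E<p\rho(\theta/p)\}$, let $d>Npy+m$, and let $\Lambda$ be the image of $H^\T_{2d}(U_p;\Zp)$ in $H^\T_{2d}(U_p)=\cP$. If $\phi\in\Lambda$ and $j\leq d$, then $p^j[\hat\phi]_j$ lies in the image of $H^\T_{2j}(U;\Zp)$.
\item If $\psi\in\cP$ is $p$-integral, $-1\leq j<d$ and $[\psi]_j=0$ in $H^\T_{2j}(U;\Zp)$, then $p^{-j-1}\psi=\hat\phi$ for some $\phi\in\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By exhaustion we can assume that $\rho$ is generic. The critical points of $E/\rho^2$ in $U$ satisfy $|\mu|\leq\varepsilon\sqrt E$. So $U$ arises from $\cL^0$ by attaching handles whose orbit spaces have dimension at most $\iota+1+\dim X^\tau\leq2Ny+2m$. Their isotropy groups are finite, and of order prime to $p$ outside $U^{\mathrm{sing}}$.

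(2), (3) By (1), the functions $\phi_0$ with $\phi\in\Lambda$ are those coming from the $p$-th iterate of $U$. The Borel construction of this iterate is the circle bundle over $U_\T\times\CP^\infty$ with Euler class $u-pu'$, where $u'$ belongs to the rotation of the iterated loops. By the Gysin sequence, its classes of degree $2d$ project precisely onto the sequences $\alpha_i\in H^\T_{2i}(U;\Zp)$, $i\leq d$, with $u\cap\alpha_i=p\alpha_{i-1}$. Pairing with $x^ku'^{\,d-k}=p^{k-d}x^ku^{d-k}$ shows that rationally $\alpha_i=p^i[\hat\phi]_i$. This proves (2). For (3) take $\alpha_i=p^{i-j-1}[\psi]_i$ for $i>j$ and $\alpha_i=0$ otherwise.
\end{proof}

\begin{prp}\label{prp:perfect}
The rational homology of each $X^\tau$ is even. For regular levels $y<y'$ we have $H^\T_{2j+1}(\cL^{y'},\cL^y)=K^j_{y'}/K^j_y$.
\end{prp}
\begin{proof}
If $t$ is an integer, then $Y^\tau$ is empty or an $S^{2n-1}$-bundle over a sphere $S^{2n+1}$. Its two odd generators transgress to polynomials in $z,w$. These form a regular sequence because the action is almost free. Hence $X^\tau$ has even homology in this case.

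Let $y$ be irrational, $p$ large and $k=\lceil py\rceil+2$. We claim that $H^\T_{2Nk}(\cL,\cL^{py};\F_p)=0$. By the index formula, critical manifolds with $t>k$ have $\iota=\iota(\theta,t-k)+2Nk>2Nk$. Those with $py<t\leq k$ have no $p$-isotropy. For $t<k$ they satisfy $\iota+\dim X^\tau<2Nk$ by Lemma \ref{lem:index}, and for $t=k$ they contribute only in odd degrees. This proves the claim.

Lemma \ref{lem:total} now gives $H^\T_{2Nk-1}(\cL^{py};\F_p)=0$. By Lemma \ref{lem:iterate}(1) the same holds for the $p$-th iterate of $\cL^y$. The above Gysin sequence identifies the homology of this iterate with $H^{S^1}_*(\cL^y;\F_p)\otimes H_*(\CP^\infty;\F_p)$, where $S^1$ is the first factor of $\T$. So, for odd $i$, the group $H^{S^1}_i(\cL^y;\F_p)$ vanishes for all large $p$. The integral homology is finitely generated over $\Z[q^{\pm1}]$, so generic freeness gives $H^{S^1}_i(\cL^y;\Q)=0$.

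By the Gysin sequence for $u$, the homology $H^\T_*(\cL^y)$ is even and $u$ acts surjectively on it. With Lemma \ref{lem:iterate}(1) we obtain $H^\T_{2j}(\cL^y)=\cP/K^j_y$. Both claims follow from the exact sequence of the pair.
\end{proof}

We finally adjust the constant $c$. This does not affect the statements above.

\begin{lem}\label{lem:cycle}
For large $c$ there are a finite $S^1$-complex $Z$ of dimension $2N+2m+1$, a rational cycle $[Z]$ of this dimension and an equivariant map $Z\to\{\theta=0,\,E\leq1\}$ with the following properties. The set $\{E=1\}\subset Z$ is a copy of $Y=Y^{(0,1)}$. Near it, $Z$ is a smooth family of smooth loops with fundamental class $[Z]$, and $E$ has a nondegenerate maximum along $Y$.
\end{lem}
\begin{proof}
The negative disk bundle over $Y^{(0,1)}$ has dimension $2N+2m+1$. Its boundary bounds at a lower level, since $H^{S^1}_{\mathrm{odd}}(\cL^y)=0$. This yields $Z$, except for the condition $\theta=0$. On $Z$ we have $\theta^2\leq C(1-E)$ for some $C$. By Legendre duality the energy $E'$ for the constant $c+2C$ satisfies
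\[
E'(\gamma,0)\leq E(\gamma,\theta)+\theta^2/2C\leq1-(1-E(\gamma,\theta))/2
\]
on $Z$. So we replace $c$ by $c+2C$ and $(\gamma,\theta)$ by $(\gamma,0)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Fixed point sets of single elements}
The core of the proof is the following statement.

\begin{prp}\label{prp:main}
Let the weights and the lift be arbitrary. After a suitable scaling, the conclusions (1)--(3) of Theorem B hold for all $Y^{(\theta,t)}$ with $t>0$, where $I=\{i\mid t-a_i\theta\in\Z\}$ and $J=\{j\mid t+a_j\theta\in\Z\}$.
\end{prp}

We proceed in six steps and keep the scaling of Section \ref{sec:pre} until the last one. Set $h=N/m$. Fix $0<b_0<1/\nu$ and an irrational $b>b_0$ with $Nb>2m+A+1$. For a large prime $\ell$ put
\[
L=\ell-b,\qquad L'=\ell-b_0,\qquad d=N\ell-m-2.
\]
By Lemma \ref{lem:index} we have $K^j_L=0$ for $j>d-A$, and all critical manifolds above $L'$ have index at least $2d+5$. Implied constants below do not depend on $\ell$.

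\medskip\noindent
a) \emph{Long geodesics.} Let $B=\{\sqrt E<L',\,|\theta|<L^{2/3}\}$. Let $V\subset K^d_\infty$ consist of the functions that die in $\cL^L\cup B$ in degree $d$.

For $n>0$ choose $\kappa_n:\R\to[0,L'^2-L^2]$ which vanishes for $|\theta|\leq n$, is maximal for $|\theta|\geq n+L^{2/3}/2$, and satisfies $\kappa_n'=O(L^{1/3})$ and $\kappa_n''=O(L^{-1/3})$. Consider the pair
\[
W_n=\bigl(\{E+\kappa_n<L'^2\},\{E+\kappa_n<L^2\}\bigr).
\]
The critical points of $E+\kappa_n$ between these two levels lie on arcs, along which the function is strictly convex. So they form manifolds $Y^\tau$ of index $\iota$, at most one for each $\tau$, with $L-O(1)\leq t<L'$. Those with $t>L$ have $|\theta|\leq n+O(L^{2/3})$. The others do not contribute to degrees above $2(d-A)+1$.

Let $\Bbbk$ be $\Q$, or $\Zp$ for a large prime $p$ such that there is no $p$-isotropy in this range of $t$. For instance, $p=\ell$ is allowed. All local homology groups are then free and odd, so all local homology classes extend. We put $M_\Bbbk=H^\T_{2d+1}(\cL,\cL^L;\Bbbk)$ and call an element of it \emph{local} if it comes from $W_n$ with $n=L^{2/3}/2$. The boundary of a local class lies in $V$, and by excision it is represented in $B\cap\cL^L$. Since $\kappa_n=0$ near all critical manifolds with $0\leq\theta<1$, the translates of the local classes generate $M_\Bbbk$. In particular, $V$ generates $K^d_\infty$ over $\Q[q^{\pm1}]$.

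A \emph{strand} is a pair $(s+\Z,i)$ with $1\leq i\leq m_s$. There are $A$ strands. The \emph{interval} of a strand is the convex hull of the points of $s+\Z$ at which some element of $V$ has a pole of order at least $i$. It is non-empty, because $K^d_\infty$ has finite codimension in $\cP$. Let $\Delta$ be the product, over all strands, of the factors $x-s'$ with $s'\in s+\Z$ in the interval.

\begin{lem}\label{lem:local}
The intervals lie in $[-O(L),O(L)]$ and
\[
\deg\Delta=(m+1)hL+O(L^{2/3}).
\]
Each element of $V$ has the form $P/\Delta$ with $\deg P=O(L^{2/3})$.
\end{lem}
\begin{proof}
The set $B\cap\cL^L$ lies in components of a tent of height $L$ on which $\theta=O(L)$. So the first claim follows from Lemma \ref{lem:iterate}(1).

Let $V_n$ be the span of the $q^kx^iV$ with $|k|\leq n$ and $i<A$. Its elements die in degree $j=d-A+1$ in the larger set of $W_{n+L^{2/3}}$, and no non-zero element dies in the smaller one. The critical manifolds with $L<t<L'$ contribute $\operatorname{rank}K^j_{L'}\leq A$ dimensions in degree $2j+1$ per unit interval of $\theta$. Hence, uniformly in $n$,
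\[
\dim V_n\leq2An+O(L^{2/3}).
\]

Let $\cP_n\subset\cP$ consist of the functions whose denominator divides $\Delta_n=\operatorname{lcm}_{|k|\leq n}q^k\Delta$. It has dimension $\deg\Delta+2An$. The quotient $\cP_{n+1}/\cP_n$ is the sum of two $A$-dimensional $\Q[x]$-modules, which belong to the new right and left endpoints of the intervals. By the definition of the intervals, they are generated by $q^{n+1}V$ and $q^{-n-1}V$, respectively. By the Cayley--Hamilton theorem $V_{n+1}$ surjects onto their sum (compare \cite{GL}).

Thus the maps $\cP_n/V_n\to\cP_{n+1}/V_{n+1}$ are onto. Their direct limit is a quotient of $\cP/K^d_\infty$, which has dimension $d+\lfloor d/m\rfloor+1=(m+1)hL+O(1)$. Taking $n$ large gives the upper bound for $\deg\Delta$. The remaining claims follow from the order of vanishing in Lemma \ref{lem:total}.
\end{proof}

\noindent
b) \emph{A duality.} Let $W=(\cL^b,\cL^{b_0})$. Fix a homogeneous basis $(e_i)$ of $H^\T_*(W)$ over $\Q[q^{\pm1}]$. It is also a basis modulo large $\ell$. Let $H^*_c(W)\subset H^*_\T(W;\F_\ell)$ be the span of the functionals $e^*_{i,k}$ dual to the $q^ke_i$.

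\begin{lem}\label{lem:dual}
There are isomorphisms
\[
\Phi:H^n_c(W)\to H^\T_{2N\ell-n}(\cL^{L'},\cL^L;\F_\ell)
\]
that commute with $x$ and $u$. For $n=2m+3$ the class $q^{-k}\Phi(e^*_{i,k})$ is the reduction of a local class.
\end{lem}
\begin{proof}
Consider the tuples $((\gamma_i)_{i\in\Z/\ell},\lambda,\theta)\in Z^\ell\times(0,1)\times\R$ with
\begin{equation}\label{eq:glue}
\gamma_i(\lambda)=(\theta/\ell)\cdot\gamma_{i+1}(0)\quad\text{for all }i.
\end{equation}
Such a tuple defines two paths with twist $\theta$, hence two points of $\cL$. The first is the concatenation of the pieces $(i\theta/\ell)\cdot\gamma_i|_{[0,\lambda]}$. The second is the concatenation of the pieces $(i\theta/\ell)\cdot\gamma_i|_{[\lambda,1]}$, each traversed backwards. Every piece is given time $1/\ell$. Both constructions are equivariant for $G=S^1\times\Z_\ell<\T$, where $\Z_\ell$ permutes the $\gamma_i$ cyclically. The two energies satisfy
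\begin{equation}\label{eq:energy}
\frac{E_1}{\lambda}+\frac{E_2}{1-\lambda}=\ell\sum_iE(\gamma_i)\leq\ell^2,\qquad\text{so}\qquad\sqrt{E_1}+\sqrt{E_2}\leq\ell.
\end{equation}

We restrict to the open set of tuples for which $\sqrt{E_1}>b_0$, $\sqrt{E_2}>L$ and the first loop is not in $\cL^{\mathrm{sing}}$. There $\lambda$ stays away from $0$ and $1$, and the isotropy groups of $G$ have order prime to $\ell$. The invariant cycle $[Z]^\ell\times(0,1)\times\R$, capped with the Thom class of \eqref{eq:glue}, gives a locally finite cycle modulo $\ell$ in the quotient by $G$. Its dimension is $2N\ell+1$. We cap it with a generator of $H^1(\Z_\ell;\F_\ell)$ and push it forward. The result is a $\T\times\T$-equivariant class of degree $2N\ell$, locally finite in $\theta$, of
\[
\bigl(\cL^b,\cL^{b_0}\cup(\cL^b)^{\mathrm{sing}}\bigr)\times(\cL^{L'},\cL^L).
\]
The first pair has the homology of $W$, because $b/\ell$ is smaller than all lengths. We let $\Phi$ be the slant product with this class. It commutes with $x$ and $u$, since $G$ acts diagonally.

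The handle decomposition of $W$ is $q$-periodic, and on each component of $(\cL^b)^{\mathrm{sing}}$ the twist varies by $O(1)$. So $e^*_{i,k}$ is represented by a cocycle supported in $|\theta-k|\leq O(1)$. Both loops have the same twist, so the same holds for the cycle $\Phi(e^*_{i,k})$. This proves the last claim.

By \eqref{eq:energy}, $\Phi$ respects the filtrations by levels, with a length $t$ corresponding to $\ell-t$. It remains to show that it is an isomorphism on the graded pieces. These maps are computed by intersecting our cycle with the product of the positive disk bundles over $Y^\tau$ and $Y^{\tau'}$, where $\tau=(\theta,t)$ and $\tau'=(\theta,\ell-t)$. At an intersection point equality holds in \eqref{eq:energy}. Hence all $\gamma_i$ lie in $Y$, $\lambda=t/\ell$, and both loops are critical. So the intersection is the graph of $r:Y^\tau\to Y^{\tau'}$. By Lemma \ref{lem:index} it has the expected dimension $2N\ell+2-\iota(\tau)-\iota(\tau')$.

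To check transversality, take a tangent vector that satisfies the linearization of \eqref{eq:glue} and has no negative component in either loop. On this vector the Hessian of $E_1/\lambda+E_2/(1-\lambda)$ is a sum of three non-negative terms, coming from $E_1$, $E_2$ and $\lambda$. The Hessian of $\sum E(\gamma_i)$ is non-positive. By \eqref{eq:energy} all terms vanish. So $\lambda$ is stationary, the $\gamma_i$ vary in $Y$, and the first loop varies in $Y^\tau$. The vector is thus tangent to the graph, and the intersection is transverse.

Capping the fundamental class of $Y^\tau/G$ with the generator of $H^1(\Z_\ell;\F_\ell)$ and projecting to $X^\tau$ gives a unit multiple of the fundamental class on each component. So the graded map is Poincar\'e duality of $X^\tau$, up to units.
\end{proof}

\noindent
c) \emph{The limit intervals.} By Lemma \ref{lem:local} we can fix a sequence of primes $\ell\to\infty$ along which the interval of each strand, divided by $L$, converges to an interval $[\alpha,\beta]$. The limit intervals over the same class $s+\Z$ are nested, and
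\begin{equation}\label{eq:sum}
\sum_{\text{strands}}(\beta-\alpha)=(m+1)h.
\end{equation}

\begin{lem}\label{lem:positive}
Every limit interval has positive length.
\end{lem}
\begin{proof}
Otherwise the interval of some strand $(s+\Z,m_s)$ has length $o(\ell)$. Let $\omega(\phi)$ be the coefficient of $(x-s)^{-m_s}$ in $\phi$. Then $\omega$ vanishes on $q^kV$ unless $k$ lies in an interval of length $o(\ell)$. We can therefore scale $\omega$ so that it maps $M_{\Z_{(\ell)}}$ onto $\Z_{(\ell)}$.

By Lemma \ref{lem:dual}, $\omega\circ\Phi$ is a non-zero class $v\in H^\T_{2m+3}(W;\F_\ell)$. It is a combination of classes $q^ke_i$ with $k$ in an interval of length $o(\ell)$. Since $\omega$ annihilates $(x-s)\cP$, we have $(x-su)\cap v=0$.

The boundary map $H^\T_{2m+3}(W)\to\cP$ is injective and does not depend on $\ell$. So it stays injective modulo large $\ell$, and $\partial v\neq0$. As $\partial v$ is annihilated by $x-s$, it consists of simple poles at sectors congruent to $s$ modulo $\ell$. An interval of length $o(\ell)$ contains at most one such sector. But the residues of a boundary sum to zero, as one sees by pairing with $u^{m+1}$. This is a contradiction.
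\end{proof}

\noindent
d) \emph{Geodesics of arbitrary length.} For $\sigma\in\R$ and $y>0$ define
\[
D_{\sigma,y}=\prod_{\text{strands}}\ \prod_{s'\in(s+\Z)\cap(\sigma+y[\alpha,\beta])}(x-s'u).
\]
Each factor is present for $\sigma$ in a closed interval $s'-y[\alpha,\beta]$. We call $\sigma$ \emph{generic} if it is not an endpoint of one of these intervals. We call $y$ \emph{generic} if it is not a length, $hy\notin\Z$, and no left endpoint is also a right endpoint. By Lemma \ref{lem:positive} and the nesting, the non-generic $y$ form a discrete set.

Let $\cJ_y\subset\Q(x,u)$ be the $R$-module generated by all $1/D_{\sigma,y}$. We grade it by $\deg x=\deg u=1$. Setting $u=1$ identifies each part $(\cJ_y)_{-o}$, $o\geq1$, with a submodule of $\cP$. It is spanned by the functions $x^i/D_{\sigma,y}$ with $\deg D_{\sigma,y}-i\geq o$.

\begin{prp}\label{prp:scale}
Let $y$ be generic and $o=j+\lfloor hy\rfloor+2\geq1$.
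\begin{enumerate}
\item If $\sigma$ is generic and $\deg D_{\sigma,y}-i\geq o$, then $x^i/D_{\sigma,y}$ dies in degree $j$ in every tent at $(\sigma,y)$.
\item $(\cJ_y)_{-o}\subset K^j_y$, and the quotient is a torsion module over $\Q[q^{\pm1}]$.
\end{enumerate}
The same holds if $s+\Z$ is replaced by $-s+\Z$ in the definition of $D_{\sigma,y}$.
\end{prp}
\begin{proof}
By the prime number theorem for arithmetic progressions we can choose primes $p\equiv1\pmod\nu$ with $L/p<y$ and $L/p\to y$. For the last sentence of the proposition one takes $p\equiv-1$ instead. There is no $p$-isotropy within bounded distance of the level $L$. Let $e$ be maximal such that the boundaries of all local classes over $\Zp$ have the form $p^eP/\Delta$ with $P\in\Zp[x]$.

We first show that $e\leq\lfloor hy\rfloor$. Let $k=\lceil(d+1)/m\rceil=hL+O(1)$. The generator of $H_{2mk}(\Omega\Sigma;\Zp)$ gives a class of $\cL$ that is annihilated by $u$. It lifts to $\cL^L$, because $H^\T_{2mk}(\cL,\cL^L;\Zp)=0$. The corresponding function $\phi$ is thus the boundary of an element of $M_{\Zp}$. Hence its expansion at infinity has coefficients in $p^e\Zp$. On the other hand $\Res(x^{(m+1)k}\phi)=\langle[\phi]_{mk},\varpi^k\rangle$ is a unit times $k!$, since $H^*(\Omega\Sigma;\Z)$ is a divided power algebra. So $e\leq\lfloor k/p\rfloor=\lfloor hy\rfloor$.

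Next suppose that $e\leq e'$ for infinitely many $\ell$. We prove (1) with $e'$ in place of $\lfloor hy\rfloor$. Choose a local class with boundary $p^eP/\Delta$ and $P\not\equiv0$ modulo $p$. As $\deg P=o(p)$, there is an integer $n=p\sigma+o(p)$ such that $P(-n)$ is a unit. Put $\phi=q^n(p^{e'}P/\Delta)$, and let $U$ be the given tent. The class $[\phi]_d$ is represented over $\Zp$ in $q^nB\cap\cL^L$. We apply Lemma \ref{lem:iterate}(2) with $\rho$ scaled by $L/py$, and find that $p^j[\hat\phi]_j$ is $p$-integral in $U$ for all $j\leq d$. This property passes from $\phi$ to $x\phi$, with $d-1$ in place of $d$.

The factors of $q^n\Delta$ with roots in $p\Zp$ form the polynomial $D_0=D_{\sigma,y}(x,p)$, which has bounded degree. The other factors and $q^nP$ are units in $\Zp[x]/(D_0)$. So, for bounded $j$, the property holds for all $p^{e'}x^i/D_0$. If $o'=\deg D_0-i\geq1$, then
\begin{equation}\label{eq:hat}
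(p^{e'}x^i/D_0)^{\wedge}=p^{e'+1-o'}x^i/D_{\sigma,y}.
\end{equation}
For $o'\geq j+e'+2$ the class $[x^i/D_{\sigma,y}]_j$ is therefore $p$ times a $p$-integral class, for infinitely many $p$. The components of $U$ have finitely generated homology, so this class vanishes.

With $e'=\lfloor hy\rfloor$ we obtain (1) and the inclusion in (2). Suppose that $e'=\lfloor hy\rfloor-1$ were possible. By \eqref{eq:sum} the mean of $\deg D_{\sigma,y}$ over $\sigma$ is $(m+1)hy$. So there is a generic $\sigma$ with $\delta=\deg D_{\sigma,y}>(m+1)(e'+1)$. Then $1/D_{\sigma,y}\in K^j_\infty$ for $j=\delta-e'-2\geq m(e'+1)$, contradicting Lemma \ref{lem:total}. Hence $e=\lfloor hy\rfloor$ for large $\ell$.

It remains to bound the quotient in (2), and we can assume $j\geq-1$. Let $\psi\in K^j_y$. By Lemma \ref{lem:iterate}(3) we have $p^{-j-1}\psi=\hat\phi$ for a class $\phi$ of $H^\T_{2d}(\cL^L;\Zp)$. Some $(q^p-1)^n\phi$ vanishes in $\cL$. It is then a sum of translates of functions $p^eP/\Delta$. Since $y$ is generic, the factors of any translate of $\Delta$ with roots in $p\Zp$ form a divisor of some $D_{\sigma,y}(x,p)$. By \eqref{eq:hat}, $(q-1)^n\psi$ is a $\Zp$-combination of terms $p^{o-o'}x^i/D_{\sigma,y}$. The terms with $o'\geq o$ lie in $(\cJ_y)_{-o}$ and the others are divisible by $p$.

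Consequently, every homomorphism $\cP\to\Q[q^{\pm1}]$ that vanishes on $(\cJ_y)_{-o}$ maps $\psi$ to an element that is zero modulo infinitely many primes. This proves (2).
\end{proof}

\begin{lem}\label{lem:symmetric}
Each limit interval has the form $[-v,v]$. The strands $(s+\Z,i)$ and $(-s+\Z,i)$ have the same $v$.
\end{lem}
\begin{proof}
Let $D^-_{\sigma,y}$ denote the polynomials defined with $-s+\Z$. Given $\ell$, choose a generic $y$ slightly below $L'$. Then $K^d_y=K^d_\infty$. By Proposition \ref{prp:scale} there is $\sigma\in[0,1]$ such that $1/D^-_{\sigma,y}$ dies in degree $d$ in all tents at $(\sigma,y)$. One of them lies in $\cL^L\cup B$. So $D^-_{\sigma,y}(x,1)$ divides $\Delta$. Letting $\ell\to\infty$, we see that the limit interval of $(s+\Z,i)$ lies in that of $(-s+\Z,i)$. By symmetry they are equal. The reversal shows that $V$ is invariant under $x\mapsto-x$, so the two intervals are also mirror images.
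\end{proof}

\noindent
e) \emph{The critical manifolds.} Fix any $t>0$. Let $\cJ^\circ\subset\cJ=\cJ_t$ be generated by the $1/D_{\sigma,t}$ with generic $\sigma$. By Lemma \ref{lem:symmetric} we have $\cJ_{t-\delta}=\cJ^\circ$ and $\cJ_{t+\delta}=\cJ$ for small $\delta$. Let $g^\pm_\sigma$ be the product of those factors of $D_{\sigma,t}$ for which $\sigma=s'\pm vt$. The polynomials $g^+_\sigma$ and $g^-_\sigma$ are coprime.

The intervals on which the copies of a given factor are present are nested. So the submodules generated by the $1/D_{\sigma',t}$ with $\sigma'\leq\sigma$ and with $\sigma'\geq\sigma$ intersect in $R\cdot D_{\sigma,t}^{-1}$. Thus $\cJ$ is obtained by gluing the modules $R\cdot D_{\sigma,t}^{-1}$ of consecutive endpoints along the module of the generic points between them. It follows that
\begin{equation}\label{eq:quot}
\cJ/\cJ^\circ=\bigoplus_\sigma R/(g^+_\sigma,g^-_\sigma)\cdot D_{\sigma,t}^{-1}.
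\end{equation}

\begin{lem}\label{lem:rings}
Let $\tau=(\theta,t)$. If $ht\notin\Z$, then $H^*(X^\tau)=R/(g^+_\theta,g^-_\theta)$. If $ht\in\Z$, then $\deg g^+_\theta=\deg g^-_\theta$ and $H^*(X^\tau)=R/(g^+_\theta,(g^+_\theta-g^-_\theta)/u)$.
\end{lem}
\begin{proof}
Let $ht\notin\Z$. Propositions \ref{prp:perfect} and \ref{prp:scale} give an $R$-linear map from $\cJ/\cJ^\circ$ to
\[
H^\T_*(\cL^{t+\delta},\cL^{t-\delta})=\bigoplus_\theta H_{*-\iota}(X^{(\theta,t)})
\]
whose kernel and cokernel are torsion over $\Q[q^{\pm1}]$. There is a tent at $(\sigma,t+\delta)$ that is contained in $\cL^{t-\delta}\cup\{|\theta-\sigma|\leq O(\delta)\}$. It misses the positive disk bundles at level $t$ with $\theta\neq\sigma$. By Proposition \ref{prp:scale}(1), the summand $\sigma$ of \eqref{eq:quot} is therefore mapped into the summand $\theta=\sigma$. So the kernel and cokernel are free over $\Q[q^{\pm1}]$, hence zero. Thus $H_{*-\iota}(X^\tau)$ is a cyclic graded $R$-module. It is indecomposable, so $X^\tau$ is connected or empty. Poincar\'e duality gives the claim.

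Let $ht\in\Z$. Now $\lfloor hy\rfloor$ jumps at $y=t$. So the inclusions $K^j_{t-\delta}\subset K^j_{t+\delta}$ show that $\cJ^\circ\subset u\cJ$ in negative degrees, up to torsion. In these degrees $\cJ/u\cJ$ has total rank $\operatorname{rank}\cJ_{-1}=A$. By \eqref{eq:quot},
\[
A\leq\sum_{0\leq\sigma<1}\min(\deg g^+_\sigma,\deg g^-_\sigma).
\]
Each of the two degrees sums to $A$, so they agree for every $\sigma$. The argument of the first case now applies to $u\cJ/(u\cJ\cap\cJ^\circ)=u\cdot(\cJ/\cJ^\circ)$. The annihilator of $u$ in $R/(g^+_\theta,g^-_\theta)$ is the ideal in the statement.
\end{proof}

\noindent
f) \emph{Time reversal.} We use induction on $A$ and assume Proposition \ref{prp:main} for all systems of at least two weights with smaller sum.

\begin{lem}\label{lem:axis}
If $g^+_{1/2}\neq1$ at some level $t>0$, then $ht\in\Z$.
\end{lem}
\begin{proof}
Suppose that $ht\notin\Z$ and let $\tau=(\frac12,t)$. The reversal followed by $q$ induces $r$ on $X^\tau$. It acts on $R$ by $(x,u)\mapsto(x-u,-u)$, and it interchanges $g^+_{1/2}$ and $g^-_{1/2}$ by Lemma \ref{lem:symmetric}. Let $n\geq1$ be their degree. By Lemma \ref{lem:rings} and the Koszul resolution, the graded trace of $r$ on $H^*(X^\tau)$, in a variable $\eta$, is
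\[
\frac{(1-\eta^n)(1+\eta^n)}{(1-\eta)(1+\eta)}.
\]
Letting $\eta\to1$, we find that the fixed point set of $r$ in $X^\tau$ has Euler characteristic $n$.

After moving along the flow, a fixed point is represented by $y\in Y^\tau$ with $ry=\alpha\cdot y$ for some $\alpha\in S^1$. Then $y'=\varphi_{t/2}y$ satisfies $ry'=(\alpha-\frac12)\cdot y'$. Let $\Gamma<S^1$ be the common stabilizer of $y$ and $y'$. We have $2\alpha\in\Gamma$. Neither $\alpha$ nor $\alpha-\frac12$ lies in $\Gamma$, since $r$ acts freely on $Y$. So $\Gamma$ has even order.

Hence $y$ lies in $Y'=Y^{(1/2,0)}$. If non-empty, this is the manifold $Y$ of the totally geodesic suborbifold defined by the even weights. We halve these weights, which turns $\tau$ into $(0,t)$. By induction, $Y'\cap Y^\tau$ is empty or all of $Y'$. In the second case $r$ is an antisymplectic involution of the closed orbifold $Y'/T^2$, whose dimension is $2$ modulo $4$. It reverses the orientation and so has Lefschetz number zero. In both cases $n=0$, a contradiction.
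\end{proof}

For each strand the lemma says that $h(k+\frac12-s)/v$ is an integer for all large integers $k$. So $n=h/v$ is an integer and $n(s-\frac12)\in\Z$. Let $S_n\subset\R/\Z$ be the multiset of the classes of the strands with $v=h/n$, and let $c_n(k)=\sum_{s\in S_n}e^{2\pi iks}$. Then $|c_n|$ is even and $n$-periodic. For $ht=j\in\Z_{>0}$, Lemma \ref{lem:rings} says that the multisets $\bigcup_n(S_n+j/n)$ and $\bigcup_n(S_n-j/n)$ coincide. That is,
\[
\sum_nc_n(k)\sin(2\pi jk/n)=0\qquad\text{for all integers }j,k>0.
\]
Suppose that $c_n(k)\neq0$ and $2k\notin n\Z$ for some $n$, and take $k>0$ minimal with this property. Then $k<n/2$ for every such $n$. Sines with distinct frequencies in $(0,\frac12)$ are linearly independent as functions of $j$, so this is impossible. Hence each $S_n$ is invariant under translation by $2/n$.

So $S_n$ is a union of cosets of the subgroup generated by $2/n$. A coset contributes $h$ to the sum \eqref{eq:sum} if $n$ is even, and $2h$ if $n$ is odd. There are $m_0=m+1$ strands over $0$, so $m+1$ of the cosets contain $0$. By \eqref{eq:sum} there are no other cosets, and all $n$ are even. The strands therefore form $m+1$ groups $\frac1{a'_j}\Z/\Z$, with $v=h/2a'_j$. As a multiset their union equals that of the groups $\frac1{a_j}\Z/\Z$. Successively removing a group of maximal order shows that $a'=a$ up to permutation.

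We now scale lengths by $h/2$, so that $h=2$ and $v=1/a_j$. On $X^\tau$ we have $z=\theta u-x$ and $w=tu$. Thus $g^\pm_\theta$ are non-zero multiples of the polynomials $g^\pm$ of Theorem B. If $2t\notin\Z$, then $I$ and $J$ are disjoint, and otherwise $I=J$. So Lemma \ref{lem:rings} is the statement of Proposition \ref{prp:main}, with the zero ring corresponding to the empty set. \qed

\subsection{Orbifolds of geodesics and geodesic periods}

\begin{proof}[Proof of Theorem B]
We scale as in Proposition \ref{prp:main}. Then $X^{(0,1)}$ has the dimension of $\Orb_g$, so $\varphi_1=\mathrm{id}$. For $t\notin\Z$ the map $\varphi_t$ has no fixed points.

A finite subgroup $K<T^2$ is generated by $K_0=K\cap(S^1\times0)$ and one further element $\tau$. If fewer than two weights are divisible by $|K_0|$, then $Y^{K_0}$ is empty, in agreement with (3). Otherwise $Y^{K_0}$ is the manifold $Y$ of the totally geodesic suborbifold defined by these weights, and $\varphi$ restricts to a lift. The map $\varphi_t$ has fixed points on $Y^{K_0}$ exactly for $t\in\Z$. So the scaling of Proposition \ref{prp:main} for the suborbifold is the given one. The proposition, applied to $(Y^{K_0})^\tau=Y^K$, proves the claim.
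\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem B all $Y^K$ are connected or empty, and their dimensions depend only on the weights. A finite group $K$ is an isotropy group if and only if $Y^K\neq\emptyset$ and $\dim Y^{K'}<\dim Y^K$ for all $K'\supsetneq K$. So the isotropy groups do not depend on the metric.

A geodesic with isotropy group $K$ has period $|K_0|/|K|$. There is one such oriented geodesic if $Y^K/T^2$ is a point, and there are infinitely many otherwise. Time reversal acts on the isotropy groups by $(\theta,t)\mapsto(\theta,-t)$. Hence the periods and their multiplicities do not depend on the metric.

It remains to compute them for the standard metric. Its horizontal great circles are $e^{2\pi it}\zeta^++e^{-2\pi it}\zeta^-$, where $\zeta^\pm\in\mathbb C^{m+1}$ are Hermitian orthogonal and $\sum a_j|\zeta^+_j|^2=\sum a_j|\zeta^-_j|^2$. The possible supports $I$ and $J$ of $\zeta^+$ and $\zeta^-$ are the non-empty sets with $|I\cap J|\neq1$. The isotropy group is defined by $t=a_i\theta=-a_j\theta$ for $i\in I$ and $j\in J$. It has order $\gcd\{a_i+a_j\}$, and $K_0$ has order $\gcd\{a_l\mid l\in I\cup J\}$.
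\end{proof}

\end{document}
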